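Claude

*Autonomous unpublished manuscript*

*Number Theory (Harmonic Analysis)*

# The Riemann hypothesis up to a growing height for almost all $L$-functions of a family

**Abstract.** We study a family of cusp forms on $\mathrm{GL}_n$ over $\mathbb Q$ of conductor $2^{n+1}q$, where $n=\lfloor(\log q)^{1-\varepsilon}\rfloor$, counted with harmonic weights. Along an infinite sequence of primes $q$, almost every $L$-function of the family has *all* its zeros of height at most $(\log q)^{1/2-13\varepsilon}$ simple and on the critical line. No hypothesis is assumed. The main tool is an orthogonality relation for Hecke eigenvalues which reaches beyond every fixed power of the conductor.

***L'hypothèse de Riemann jusqu'à une hauteur croissante dans une famille***

**Résumé.** *Pour une infinité de nombres premiers $q$, presque toute fonction $L$ d'une famille cuspidale de rang croissant a tous ses zéros de hauteur au plus $(\log q)^{1/2-13\varepsilon}$ simples et sur la droite critique.*

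## Abridged Version

Fix $0<\varepsilon<1/100$ and a non-zero function $\varphi$ of Gevrey class 2 supported in $[-\frac12,\frac12]$. For a large prime $q$ put $\mathcal L=\log q$ and $n=\lfloor \mathcal L^{1-\varepsilon}\rfloor$. Choose a non-trivial character $\omega$ modulo $q$ with $\omega(-1)=(-1)^n$. Let $G=\mathrm{GL}_n$, let $U$ be the upper unipotent subgroup, and put $\psi(u)=\psi_0(\frac12\sum u_{l,l+1})$, with $\psi_0$ the standard character of $\mathbb A/\mathbb Q$.

Let $F=\prod_v F_v$, where $F_v(ug)=\psi_v(u)F_v(g)$ and $F_v$ vanishes outside the $U$-translates of the following sets.

- For $p\nmid 2q$, $F_p=1$ on $G(\mathbb Z_p)$.
- $F_q(\kappa)=\omega(\kappa_{nn})$ on the group of $\kappa\in G(\mathbb Z_q)$ with last row $\equiv(0,\dots,0,*)$ modulo $q$.
- $F_2(\kappa)=(-1)^{\kappa_{12}+\dots+\kappa_{n-1,n}+\kappa_{n1}/2}$ on the Iwahori subgroup.
- $F_\infty(a\kappa)=\det\kappa\,\prod_l\varphi(n\log(a_l/a_{l+1}))$ for $a$ positive diagonal and $\kappa\in O(n)$.

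The Poincaré series $P(g)=\sum_{\gamma\in U(\mathbb Q)\backslash G(\mathbb Q)}F(\gamma g)$ is cuspidal, because $F_2$ selects simple supercuspidal representations [20]. Give a cuspidal representation $\pi$ the weight $\|P^\pi\|^2/\|P\|^2$, where $P^\pi$ is the projection of $P$. These are the harmonic weights of the Kuznetsov formula, and their sum is 1. A representation of positive weight has conductor $2^{n+1}q$ and gamma factor $\prod_j\Gamma_{\mathbb R}(s+1+\mu_j)$, with $|\mathrm{Re}\,\mu_j|<\frac12$.

**Theorem.** — *There are arbitrarily large $q_0$ such that, for all primes $q\in[q_0,2q_0]$ with at most $\sqrt{q_0}$ exceptions, the following holds. For every $T\ge1$, the $\pi$ for which $L(s,\pi)$ has a non-trivial zero of height at most $T$ that is multiple or off the critical line have total weight*
$$O\big(T(\log q)^{-1/2+12\varepsilon}\big).$$

**Corollary.** — *For every $T$, infinitely many cuspidal $L$-functions over $\mathbb Q$ satisfy the Riemann hypothesis up to height $T$, with simple zeros.*

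Weil [26] expressed the Riemann hypothesis as the positivity of a Hermitian form given by the explicit formula. For $\zeta$ this positivity is known under support conditions: see Yoshida [27], Burnol [4], Connes–Consani [6] and Zhu [28]. The same form shows that more than two thirds of the zeros are simple and critical [1], [19]. On average over Dirichlet characters it gives the proportion $0.811$ [1], after earlier work in [8].

Results on proportions leave room for off-line zeros in every member of a family. Conrey and Soundararajan [10] exclude *real* zeros for a positive proportion of quadratic characters. I know of no earlier infinite family for which the Riemann hypothesis is proved up to an arbitrary given height.

We use a mollifier of length $q^{2\theta}$, with $\theta$ close to $\mathcal L^{1/2}$. The strength of long mollifiers was pointed out by Farmer [11]. In §2 the Kloosterman terms are reduced to correlations of the mollifier with cusp forms of small rank and conductor. In §1 the Möbius function is slightly altered so that these correlations disappear. This gives a ratios formula (§3), and hence the repulsion of zeros far below their mean spacing (§4). An off-line zero and its mirror image would form a very close pair, and the expected number of such pairs is about $T\mathcal L\theta^{-3}$.

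---

## 1. Hecke eigenvalues at the primes

Let $K$ be large, $q_0=\exp(K^{2/(1-2\varepsilon)})$ and $q\in[q_0,2q_0]$, so that $K\sim\mathcal L^{1/2-\varepsilon}$. Put
$$R=K^2\log K,\quad Q=e^K,\quad y_0=\mathcal L^{1-3\varepsilon/2},\quad \theta=\mathcal L^{1/2-3\varepsilon},\quad X=q^{5\theta},\quad W=\mathcal L^{50}.$$
Each of $R,y_0,n,\mathcal L$ exceeds the preceding one by a positive power of $\mathcal L$. Implied constants never depend on a rank. A quantity is called

- *small* if it is $O_A(\mathcal L^{-A})$ for every $A$;
- *moderate* if it is at most $\exp O(\mathcal L^{10})$;
- *negligible* if it is $O(\exp(-c\mathcal L^{11}))$ for some fixed $c>0$.

All cutoffs are of Gevrey class 2. A function $w$ supported in $[-1,4\log X]$ is *regular* if $|w^{(j)}|\le M(\mathcal L^{20}j^2)^j$ for all $j$, with $M$ moderate. The tail of its Fourier transform beyond $W$ is then negligible.

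We use the polynomial ring in variables $\mathsf p_d$, indexed by prime powers $d=p^\nu$. It is graded multiplicatively by $\deg\mathsf p_d=d$, and $f_d$ denotes the part of $f$ of degree $d$. It carries the Hall product [21], for which $\mathsf p_d$ has adjoint $\nu\,\partial/\partial\mathsf p_d$. The Schur functions $s_\lambda$, with $\lambda=(\lambda_p)_p$, are orthonormal. Put $e(u)=\exp\sum u(d)\mathsf p_d/\nu$. Then
$$\langle e(u)f,\,e(v)f'\rangle=\exp\Big(\sum u(d)\overline{v(d)}/\nu\Big)\,\big\langle f(\cdot+\bar v),\,f'(\cdot+\bar u)\big\rangle.\tag{1.1}$$
To evaluate at a representation $\xi$, we replace $\mathsf p_{p^\nu}$ by $a_\xi(p^\nu)$, the sum of the $\nu$-th powers of its Satake parameters at $p$.

Let $\mathcal X_j$ be the set of unitary cuspidal $\xi$ of rank at most $K/\log^2K$ and analytic conductor at most $e^{jK}$. It lies in a union of *lines* $\{\xi_\tau=\xi\otimes|\det|^{i\tau}\}$, which carry the measure $d\tau$. A shift by $|\tau|\le10W$ maps $\mathcal X_j$ into $\mathcal X_{j+1}$. For $\xi,\xi'\in\mathcal X_6$ put
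$$D(s,\xi,\xi')=\exp\sum a_\xi(d)\overline{a_{\xi'}(d)}\,d^{-s}/\nu .$$

We use the following standard facts (see [17, §2]). In rank $k$ the Satake parameters have modulus at most $p^{1/2-1/(k^2+1)}$. If $k,k'$ are the ranks and $N,N'$ the conductors, then $D$ is $L(s,\xi\times\tilde\xi')$ times polynomials in $p^{-s}$ of degree at most $v_p(N^{k'}N'^k)$, whose inverse roots have modulus less than $p$. It is entire, except for a simple pole at $1+i\tau$ when $\xi'=\xi_\tau$. The functional equation and the conductor bound $N^{k'}N'^k$ of [5] give $|D|\le e^{O(R)}(2+|s|)^{O(K^2)}$ for $\mathrm{Re}\,s\ge-4$, away from the pole.

Landau's lemma now gives
$$\frac{D'}{D}(s)=\sum_{|\rho-3|\le3}\frac1{s-\rho}-\frac{\mathbf 1_{\xi'=\xi_\tau}}{s-1-i\tau}+O(R)\qquad(|s-3|\le\tfrac52),\tag{1.2}$$
$$\sum|a_\xi(d)|^2\Lambda(d)d^{-1-u}\ll R+1/u\qquad(0<u\le1).\tag{1.3}$$

Let $g(y)=e^{-y^2/4}/\sqrt{4\pi}$. Suppose $D_1=\sum c(d)d^{-s}$ is $D$ times an entire function of size $e^{O(R)}$ on $-4\le\mathrm{Re}\,s\le3$. A shift of contour gives
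$$\sum\frac{c(d)}d\,g(Y-\log d)=\mathrm{Res}\,\big(D_1(s)e^{(s-1)^2+(s-1)Y}\big)+O(e^{O(R)-5Y}).\tag{1.4}$$
The coefficients $\lambda(d)=\sum_{\deg s_\mu=d}|s_\mu(\xi)|^2$ of $D(s,\xi,\xi)$ are non-negative. They satisfy $\lambda(p^{km})\ge1$ at unramified $p$, and there is such a $p\ll K$.

The next four lemmas adapt arguments from [3], [12], [16] and [25]. We prove them because we need uniformity in the rank. For $c\in L^2(\mathcal X_6)$ write $f_c(d)=\int c(\xi)a_\xi(d)\,d\xi$.

**Lemma 1.1.** — *The set $\mathcal X_6$ meets $e^{O(R)}$ lines and has measure $e^{O(R)}$. There is an absolute $A_0$ such that, for $Y\ge A_0R$,*
$$\sum_{Y\le\log d\le Y+1}\frac{|f_c(d)|^2}{\nu d}\ll\|c\|^2.$$

*Proof.* — Choose one $\xi$ on each line and let $Y$ be a large multiple of $R$. The vectors $\sum_{d\le e^{2Y}}(g(Y-\log d)/d)^{1/2}e(a_\xi)_d$ lie in a space of dimension $O(e^{2Y})$. A term $d=p^{km}$ shows that their squared norms are at least $e^{-2Y}$. By (1.4) their mutual products are at most $e^{-4Y}$. If there are $N$ of them, the normalized Gram matrix gives $N^2\ll e^{2Y}(N+N^2e^{-4Y})$, so $N\ll e^{2Y}$. Each line contributes measure $e^{O(K)}$.

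The inequality is Selberg's sieve. Let $\log z$ be a large multiple of $R$, and put
$$u(d)=a_\xi(d)/\sqrt d,\qquad S=\sum_{d\le z}\lambda(d)/d,\qquad h=S^{-1}\sum_{d\le z}e(-u)_d,\qquad\Psi_\xi=e(u)\,h(\cdot-\bar u).$$
We have $h(-\bar u)=1$ and $\|h\|^2=1/S$. So the coefficient of $\mathsf p_d$ in $\Psi_\xi$ is $u(d)/\nu$ for $d>z$.

By (1.1), $\sum_d\langle\Psi_{\xi,d},\Psi_{\xi',d}\rangle d^{1-s}$ is $D$ times a Dirichlet polynomial of size $z^{O(1)}e^{O(K^2)}$, which equals $1/S$ at the pole. The residue of $D$ is $O(S)$ by (1.4). Hence $\sum_dg(Y-\log d)\langle\Psi_{\xi,d},\Psi_{\xi',d}\rangle$ is $O(e^{O(R)-5Y})$, plus $O(e^{-\tau^2})$ if $\xi'=\xi_\tau$. Integrate against $c(\xi)\overline{c(\xi')}$ and keep only the components along the $\mathsf p_d$. ∎

A *link* of $\xi$ is a pair $(\xi',\beta)$ with $\beta\ge\frac12$ a real zero of $D(s,\xi,\xi')$. Links are counted with multiplicity.

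**Lemma 1.2.** — *For an absolute $c_0>0$, each $\xi\in\mathcal X_6$ has at most one link into $\mathcal X_6$ with $\beta>1-2c_0/R$.*

*Proof.* — Suppose there are two, to $\xi'$ and $\xi''$. Put $\delta=200c_0/R$. To two points of one line at distance $\tau$ attach the number $\delta^2/(\delta^2+\tau^2)$, and to points of different lines attach 0. Let $\kappa',\kappa'',\kappa$ be the numbers attached to $(\xi,\xi')$, $(\xi,\xi'')$, $(\xi',\xi'')$. Apply (1.2), keeping only the zeros supplied by the two links:
$$0\le\delta\sum|2a_\xi+a_{\xi'}+a_{\xi''}|^2\frac{\Lambda(d)}{d^{1+\delta}}\le 6+2\kappa+4\kappa'+4\kappa''-0.99\,(8+8\kappa+4\kappa'+4\kappa'')+O(c_0).$$
This is impossible for small $c_0$. ∎

A link between members of $\mathcal X_3$ is *exceptional* if $\beta>1-c_0/R$. Put $\eta(\xi)=1-\beta$ if $\xi$ has such a link, and $\eta(\xi)=1/R$ otherwise.

Call $K$ *good* if the trivial character has no link into $\mathcal X_6$ with $\beta>1-c_0/R$. There are arbitrarily large good $K$. Indeed, if there is such a link, increase $K$ until $\beta=1-c_0/R$ and apply Lemma 1.2. By (1.3) and Lemma 1.1, all but $\sqrt{q_0}$ of the primes $q\in[q_0,2q_0]$ satisfy
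$$\int_{\mathcal X_3}\sum_{q^\nu\le X^4}|a_\xi(q^\nu)|^2q^{-\nu}\,d\xi\le q^{-1/10}.\tag{1.5}$$
**From now on $K$ is good and (1.5) holds.**

For $\xi\in\mathcal X_3$, put $\Pi=\xi\boxplus\xi^e$ if $\xi$ has an exceptional link to some $\xi^e\ne\xi$. Put $\Pi=\xi$ otherwise.

**Lemma 1.3.** — *We have $\eta=\eta(\xi)\ge e^{-O(R)}$. If $A_0$ is large enough, then for every fixed $A$*
$$\sum_{A_0R\le\log d\le AR}|a_\Pi(d)|^2\Lambda(d)/d\ll\eta\,\mathcal L^{O(1)}.$$

*Proof.* — By (1.3) we may assume that there is an exceptional link. We cannot have $\xi^e=\xi_\tau$ with $\tau\neq0$, since $\xi_{-\tau}\in\mathcal X_6$ would give a second link. So $D(s,\Pi,\Pi)=\sum\lambda(d)d^{-s}$ has a single pole, of order $m\in\{1,2\}$ at 1, and vanishes to order at least $m$ at $\beta$.

Let $E(Y)=\sum\lambda(d)d^{-\beta}g(Y-\log d)$, and let $E_1,E_2$ be its successive integrals from $-\infty$. The Mellin integrand of $E-\eta E_1$ (if $m=1$) or of $E-2\eta E_1+\eta^2E_2$ (if $m=2$) contains the factor $((s-1)/(s-\beta))^m$, and so has no pole. Hence $E\le2\eta E_1+e^{-3Y}$ for $Y\ge Y_1$, a large multiple of $R$.

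As in Lemma 1.1, $E(Y_1)\ge e^{-2Y_1}$, while $\frac12\le E_1(Y_1)\le e^{O(R)}$. This bounds $\eta$ below and gives $E\le3\eta E_1$ for $Y\geq Y_1$. Thus $E_1(Y)-E_1(Y_1)\ll\eta RE_1(Y_1)$ for $Y\ll R$. The identity $\lambda\log=\lambda*(|a_\Pi|^2\Lambda)$ now gives
$$\Big(\sum_{\log d\le2Y_1}\frac{\lambda(d)}{d^\beta}\Big)\sum_{2Y_1\le\log d\le AR}\frac{|a_\Pi(d)|^2\Lambda(d)}{d^\beta}\ll\eta R^2E_1(Y_1).$$
The first factor is $\gg E_1(Y_1)$. ∎

Define $r(\xi,p)$ by letting $p^{1/2-r(\xi,p)}$ be the largest modulus of a Satake parameter at $p$.

**Lemma 1.4.** — *For $\xi\in\mathcal X_3$, the sums*
$$\sum_{\substack{\text{non-exceptional}\\ \text{links into }\mathcal X_3}}e^{-(1-\beta)y_0/4}\qquad\text{and}\qquad\sum_{p\le Q}e^{-r(\xi,p)y_0/4}$$
*are small multiples of $\eta(\xi)$. For each $p\le Q$ we have $\int_{\mathcal X_3}e^{-r(\xi,p)y_0/4}d\xi\ll\mathcal L^{O(1)}$.*

*Proof.* — Let $H$ be a function satisfying a formula like (1.2), with $H'/H=\sum c(d)d^{-s}$ and $\sum|c(d)|d^{-1-u}\ll R+1/u$. It has $O(uR)$ zeros within distance $u\ge1/R$ of 1. Suppose it has one within $2r$, where $1/R\le r\le10^{-4}$.

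By [24], if $M\ge N$ then $|z_1^j+\dots+z_N^j|\ge(|z_1|/50)^j$ for some $j\in[M,2M]$. Apply this to the numbers $r/(1+r-\rho)$ with $|\rho-1|\le1000r$, taking $M$ a large multiple of $rR$. Differentiate (1.2) $j-1$ times at $1+r$ and multiply by $r^j/(j-1)!$.

The other zeros and the remainder contribute $O(j\,1000^{-j})$. So do the terms of the Dirichlet series with $r\log d\notin[j/B,Bj]$, for a large absolute $B$. Therefore
$$\Big|\sum c(d)w_j(d)/d\Big|+|\text{polar term}|\ge e^{-O(rR)}.\tag{1.6}$$
Here $w_j$ depends only on $j$ and $r$, is bounded by 1, and is supported in $A_0R\le\log d\ll R$.

Take $H=D(s,\Pi,\xi')$ with $\xi'\in\mathcal X_4$. There is a pole only on the lines of the constituents of $\Pi$. If $\xi$ has an exceptional link, this pole has a zero at distance $\eta$. We remove that zero from the power sum and add it to the polar term. In either case the square of the polar term has integral $\ll\eta\mathcal L^{O(1)}$ over $\xi'$. The same holds for the sum in (1.6), by Lemma 1.3 and the dual form of Lemma 1.1.

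A non-exceptional link with $1-\beta\le r$ gives (1.6) on an interval of $\xi'$ of length $2r$. Each $\xi'$ serves $O(rR)$ links. So there are $\ll\eta\mathcal L^{O(1)}e^{O(rR)}$ such links.

Next take $H=\prod(1-\alpha p^{1/2-s-i\tau})$, where $\alpha$ runs over the parameters of $\Pi$ at $p\le Q$. If $r(\xi,p)\le r$, it has a zero within $r$ of 1 for a suitable $\tau$. By (1.6) and Cauchy's inequality, the powers of $p$ then contribute at least $\mathcal L^{-O(1)}e^{-O(rR)}$ to the sum of Lemma 1.3. So there are $\ll\eta\mathcal L^{O(1)}e^{O(rR)}$ such $p$. With $\xi$ in place of $\Pi$, Lemma 1.1 shows that for fixed $p$ these $\xi$ have measure $\ll\mathcal L^{O(1)}e^{O(rR)}$.

In all three sums $1-\beta$, or $r(\xi,p)$, is $\gg1/R$. The terms where it exceeds $10^{-4}$ have total mass $e^{O(R)}$. Partial summation finishes the proof, since $y_0/R\geq\mathcal L^{\varepsilon/3}$ and $\eta\ge e^{-O(R)}$. ∎

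Let $\mathcal D$ be the set of powers of primes $p>Q$, $p\ne q$. Let $\varpi$ be the square of a cutoff equal to 1 on $[2y_0,2\log X]$ and supported in $[y_0,3\log X]$. We also write $\varpi$ for the function $d\mapsto\varpi(\log d)$.

**Proposition 1.5.** — *There is a function $b$ on $\mathcal D\cap\operatorname{supp}\varpi$, with $\sum|b(d)|^2/(\nu d)$ small, such that $M^\sharp=e(b-\varpi\mathbf 1_{\mathcal D})$ has the following property. For $\xi\in\mathcal X_1$, up to a negligible error,*
$$\sum_d\frac{M^\sharp_d(\xi)}d=\begin{cases}\int e^{-i\tau y}\,d\mathfrak m(y)&\text{if }\xi=|\cdot|^{i\tau},\\ 1&\text{otherwise.}\end{cases}$$
*Here $\mathfrak m$ is a measure on $[0,\infty)$ of moderate mass which vanishes on $(\mathcal L/50,\log X)$.*

*Proof.* — We first construct $\mathfrak m$. Let $\alpha_0=\varpi(y)/y$, and use convolution exponentials. Without the upper cutoff in $\varpi$, the Laplace transform of $\exp_*(-\alpha_0)$ is a fixed entire function of $sy_0$ which tends rapidly to 1 on vertical lines. So on $(0,\log X]$ this measure has a smooth density of size $O(e^{-y/y_0})$.

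Let $t$ be that density multiplied by a cutoff equal to 1 on $[\mathcal L/50,\log X]$ and supported in $[\mathcal L/100,2\log X]$. Let $\alpha_1$ be $-\log_*(\delta_0-\exp_*(\alpha_0)*t)$, cut off between $\log X$ and $2\log X$. Since $\exp_*(\alpha_0)$ has mass $\mathcal L^{O(1)}$, the function $\alpha_1$ is regular and small. The measure $\mathfrak m=\exp_*(-\alpha_0-\alpha_1)$ equals $\exp_*(-\alpha_0)-t$ below $\log X$, so it has the required gap.

Next let $\chi$ be a cutoff equal to 1 on $\operatorname{supp}\varpi$ and supported in $[y_0/2,4\log X]$. For $c,c'\in L^2(\mathcal X_2)$ put
$$\mathcal B(c,c')=\sum_{d\in\mathcal D}\chi(\log d)\frac{\Lambda(d)}df_c(d)\overline{f_{c'}(d)},\qquad\|c\|_\eta^2=\int\eta|c|^2 .$$
We claim that
$$\mathcal B(c,c')=\sum_{\text{lines}}\int\chi\,\hat c\,\overline{\hat c'}-\sum_e\int\chi\,e^{-\eta_ey}\,\hat c_e\,\overline{\hat c'_e}+\text{small}\cdot\|c\|_\eta\|c'\|_\eta.\tag{1.7}$$
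Here $\hat c(y)=\int c(\xi_\tau)e^{-i\tau y}d\tau$ on each line. The index $e$ runs over ordered exceptional links up to a simultaneous shift. The functions $c_e,c'_e$ are the restrictions of $c,c'$ to the two sets of points joined by these shifts.

To prove (1.7), first restore the prime powers outside $\mathcal D$. Powers of $q$ are covered by (1.5). For $p\le Q$ we have $|a_\xi(d)|/\sqrt d\le Ke^{-r(\xi,p)y_0/2}$, and Lemma 1.4 applies by Schur's test.

Then use the explicit formula for $D(s,\xi,\xi')$, moving the part of the contour of height at most $W$ to a line near $\mathrm{Re}\,s=4/5$. The new contour contributes $\mathcal L^{O(1)}e^{-y_0/10}$, which is acceptable by Lemmas 1.1 and 1.3. The poles and exceptional zeros give the two main terms. Every other zero contributes at most $\mathcal L^{O(1)}e^{-(1-\beta)y_0/2}$, and Lemma 1.4 applies again by Schur's test. This proves (1.7).

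Let $\vartheta=\sqrt{\varpi/y}$, and let $\sigma$ be a finite measure on $\mathcal X_1$. Convolve $\sigma$ along the lines with the Fourier transform of $\vartheta$ truncated at $W$. This gives $c\in L^2(\mathcal X_2)$ with $\hat c=\vartheta\hat\sigma$ and $f_c=\vartheta f_\sigma$. Here and in the rest of the proof we omit negligible multiples of $\|\sigma\|$.

For $c'=c$, the first term of (1.7) is $2\pi\|c\|^2$. The second is at most $2\pi\sum_ee^{-\eta_ey_0/2}\|c_e\|^2$ in modulus, and the $c_e$ have disjoint supports by Lemma 1.2. Hence
$$\sum_{\mathcal D}\varpi|f_\sigma|^2/(\nu d)\ge\|c\|_\eta^2.$$

Now let $c'$ come from the unit mass at the trivial character. Since $K$ is good, there is no exceptional term in (1.7), and $\eta=1/R$ on the trivial line for $|\tau|\le W$. Also $\alpha_1/\vartheta$ is regular and small. With $\hat\sigma$ taken on the trivial line, we get
$$\Big|\sum_{\mathcal D}\frac{\varpi f_\sigma}{\nu d}-\int(\alpha_0+\alpha_1)\hat\sigma\Big|\le\text{small}\cdot\|c\|_\eta\le\text{small}\cdot\Big(\sum_{\mathcal D}\frac{\varpi|f_\sigma|^2}{\nu d}\Big)^{1/2}.$$
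By the Hahn–Banach theorem, the functional on the left equals $\sum bf_\sigma/(\nu d)$, up to a negligible multiple of $\|\sigma\|$, for some $b$ as in the statement. Take $\sigma$ to be a point mass and exponentiate. ∎

## 2. The Kuznetsov formula

Blomer [2] proved a large sieve for Hecke eigenvalues of level $q$ in the range $m\ll q$, where all Kloosterman terms vanish. He also showed that the Kloosterman sum of modulus $(q,\dots,q)$ vanishes for all Weyl elements but one. Lemma 2.2 below is a vanishing result of the same kind for general moduli.

From now on we use only the variables $\mathsf p_d$ with $d$ odd. Define $F_{s_\lambda}$ by moving the support of $F_p$ to the coset of $\mathrm{diag}(p^{\lambda_p})$ and multiplying by the square root of the modular character. Extend this by linearity to $F_A$, and let $P_A$ be its Poincaré series.

Shintani's formula, and [22] at $q$, give $P_A^\pi=A(\tilde\pi)P^\pi$ when all partitions have fewer than $n$ rows. We exchange the names of $\pi$ and $\tilde\pi$, which only conjugates the zeros. We write $\mathbb E$ for the weighted average.

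Call $B$ *admissible* if it has degree at most $X$, moderate norm, and partitions with at most $n/4$ rows. A *multiplier* is a product of at most $\log\mathcal L$ functions $\sum_je^{\tau\mu_j}$, with $\tau$ real and $|\tau|\le\log^2\mathcal L$.

**Theorem 2.1.** — *Let $A=C\sum_dw(\log d)M^\sharp_d$. Here $C$ is a Schur function of degree $d_0\le q^{9/10}$ with at most $n/5$ rows, and $w$ is regular and supported below $\log(X/d_0)$. For every admissible $B$ and every multiplier $h$,*
$$\mathbb E[hA\bar B]=\mathbb E[h]\,\langle A,B\rangle+\text{negligible}.$$

The case $A=1$ is included. The element $A$ is admissible, because primes $p>Q$ occur in $d$ to powers at most $(\log X)/K=o(n)$. The proof occupies the rest of this section.

**Unfolding.** By the spherical Paley–Wiener theorem [15], $\bar h$ acts as convolution by a distribution supported within distance $\log^3\mathcal L$ of $O(n)$. Let $F'$ be the image of $F_B$. Since $L^2(U\backslash G,\psi)$ is tempered, $\|F'\|_1/\|F\|_2^2$ is moderate. We have
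$$\|P\|^2\,\mathbb E[hA\bar B]=\int\sum_\gamma O_\gamma(x)\,\overline{F'(x)}\,dx,\qquad O_\gamma(x)=\int_{U_\gamma(\mathbb A)\backslash U(\mathbb A)}F_A(\gamma ux)\overline{\psi(u)}\,du .$$
Here $U_\gamma=U\cap\gamma^{-1}U\gamma$. As usual, only block antidiagonal $\gamma$ with scalar blocks contribute.

We may take $x$ diagonal. Its finite part is given by a partition occurring in $B$. Its real part has determinant 1 and entries $\exp O(\log^3\mathcal L)$. The scalar $\gamma$ contribute $2F_A(x)$. It suffices to show that the sum over the other $\gamma$ is negligible, because the case $A=B=1$ then identifies the main term.

**Sizes.** Let $a_l$ be the distance from row $l$ to the span of the rows below it, for the Euclidean or sup norm. On the support of $F_A$, the $a_l$ are at most 1 at finite places, with total product at least $1/X$. At infinity they lie within a factor 2 of $|\det|^{1/n}$. Also $X^{-1}\le|\det\gamma|_\infty\le X$.

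Let $\Delta_j$ be the minor of the last $j$ rows of $\gamma ux$ on the columns where $\gamma$ has its entries. It is a rational number times $j$ entries of $x$. It is at most 1 at finite places and at most $2^nX$ at infinity. By the product formula, these bounds exceed $|\Delta_j|_v$ by a total factor of at most $X^3$. Hence
$$v_q(\Delta_j)\le15\theta,\tag{2.1}$$
and the number of contributing $\gamma$ is moderate. By Cramer's rule the coordinates of $x^{-1}ux$ are quotients of minors by the $\Delta_j$. So $u$ lies in a box of moderate volume.

**The place $q$.** Say that $g\in G(\mathbb Q_q)$, with rows $g_l$, has property $S_m$ if $g_{n-m+1}v\in q\mathbb Z_q$ for every integral column $v$ that is supported in the first $n-m$ coordinates and killed by the lower rows. By duality this means that, modulo the lower rows, $g_{n-m+1}$ has its first $n-m$ entries in $q\mathbb Z_q$.

**Lemma 2.2.** — *For $m<n$, the integral $O_\gamma$ is unchanged if we restrict it to those $u$ for which $\gamma ux$ has $S_1,\dots,S_m$.*

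*Proof.* — Property $S_1$ holds on the support of $F_q$. Assume $S_m$, with $m\le n-2$, and fix the last $m$ rows of $g=\gamma ux$ modulo $U$. There is a combination $z=z'+z''$ of these rows, in which $g_{n-m+1}$ has coefficient $1/q$, such that $z'$ is integral and supported in the first $n-m$ coordinates, and $z''$ is supported in the last $m$.

Let $v$ be as in $S_{m+1}$. Then $zv=z'v=0$, so $1-vz''=(1-vz)(1+vz')$. The last factor fixes $F_q$. The factor $1-vz$ subtracts multiples of $z$ from the upper rows. Hence
$$F_q(g(1-vz''))=\psi_0(-g_{n-m}v/2q)\,F_q(g).$$
The matrix $1-vz''$ lies in $U$, has no entry just above the diagonal, and fixes the last $m$ rows. It therefore preserves $\psi(u)$ and the invariant measure on the fibre over these rows. Averaging over $v$ inserts the indicator of $S_{m+1}$. ∎

If a block of $\gamma$ ends just above the last $j$ rows, the lemma gives $q^{\min(j,n-j)}\mid\Delta_j$. By (2.1), a single block contains all rows except the first $k\le15\theta$ and the last $k'\le15\theta$.

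If $k=0<k'$ and $r$ is the scalar of this block, then
$$v_q(\Delta_{k'})+v_q(x_{k'+1}\cdots x_n)=-(n-k')\,v_q(r).$$
This is impossible, since the left side lies in $[1,20\theta]$. So $k\ge1$ for non-scalar $\gamma$.

**A cut with small index.** Write $\gamma=\begin{pmatrix}0&\gamma_1\\ \gamma'&0\end{pmatrix}$ with $\gamma_1\in\mathrm{GL}_k$. Fix $\gamma'$ and sum over all $\gamma_1$. Unfolding turns this sum, up to a moderate Jacobian, into an integral over $u'$, $u_1$ and $Y$ of a unimodular factor times
$$\sum_{\gamma_1\in U_k(\mathbb Q)\backslash\mathrm{GL}_k(\mathbb Q)}F_A\big(m(\gamma_1g_0,Y)\big),\qquad m(g,Y)=\begin{pmatrix}0&g\\ \gamma'u'x'&Y\end{pmatrix}.$$
Here $x=\mathrm{diag}(x',x'')$ and $g_0=u_1x''$, with $u_1$ in a compact fundamental domain for $U_k$. The unimodular factor involves $Y$ only through its last $k'+1$ rows. We restrict to $S_1,\dots,S_k$.

Let $V$ be the space of rows supported in the last $k$ coordinates. At each place let $N_j$ be the quotient norm on $V$ modulo the rows $j+1,\dots,n$ of $m$. Let $I_j\ge1$ be the factor, multiplied over all places, by which $N_j$ shrinks the volume of a basis of $V$.

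On the support we have $|\det g_0|/I_k=\prod_v\prod_{l\le k}a_l$, so $I_k\le X^2$. Properties $S_1,\dots,S_k$ give $I_j\ge q^k$ for $j\le n-k$. Let $i$ be the largest integer in $[n/3,2n/3]$ with
$$\iota:=I_i/I_{i+1}\le X^{7/n}=e^{o(K)}.$$
Write $\iota=\prod_v\iota_v$. The definition of $i$ involves only the rows below row $i$. Fix these rows, together with $u'$ and $u_1$, and put
$$\Phi(g)=\int F_A(m(g,Y))\,dY,$$
integrating over the remaining rows of $Y$. We must show that $\sum_{\gamma_1}\Phi(\gamma_1g_0)$ is negligible.

**The large primes.** Let $p>Q$ and $p\ne q$, so that $\iota_p=1$. Let $m'\in\mathrm{GL}_i$ consist of the first $i$ rows modulo the fixed ones, written in a basis of the quotient lattice adapted to $V$. If $\lambda$ has fewer than $i$ rows, then
$$F_{s_\lambda,p}(m)=c_p\,|\det m'|^{(n-i)/2}F^{(i)}_{s_\lambda,p}(m').$$
Here $F^{(i)}$ is the same function for $\mathrm{GL}_i$. The constant $c_p$ is independent of $\lambda$, $g$ and the free rows, and $|c_p|\le1$.

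Only the character of the Iwasawa entry $u_{i,i+1}$ needs checking. Two choices of row $i$ with $a_i=1$ differ by an element of $V$ with $N_i\le1$. Since $\iota_p=1$, this element also has $N_{i+1}\le1$. So it changes $u_{i,i+1}$ by a $p$-adic integer.

On $\mathrm{GL}_i$, multiplication by $M^\sharp_d$ is a spherical Hecke operator. The integral over $Y$ is an integral over a unipotent radical, so it replaces this operator by its constant term on $\mathrm{GL}_k\times\mathrm{GL}_{i-k}$. Since $M^\sharp$ is an exponential, that constant term is $\sum_{d_1d_2=d}M^\sharp_{d_1}\otimes M^\sharp_{d_2}$, up to powers of the determinants. Thus
$$\Phi=\sum_{d_2}\sum_{d_1}w(\log d_1d_2)\,d_1^{\,s}\,\mathcal T_{d_1}\Phi_{d_2},\qquad s\in\mathbb R,\ |s|\le n.\tag{2.2}$$
Here $\mathcal T_{d_1}$ is the Hecke operator of $M^\sharp_{d_1}$ on $\mathrm{GL}_k$, relative to the lattices $N_i\le1$. The function $\Phi_{d_2}$ is a moderate combination of the analogous integrals for $F_C$, in which the block of size $i-k$ has been moved by a Hecke coset of degree $d_2$.

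On the support of these integrals, the $N_i$-Iwasawa coordinates of $g$ are at least the corresponding $a_l$. Their product is fixed by the determinant, up to a factor $4^n$ at infinity. So the support has moderate height modulo $U_k(\mathbb A)$. Given the rows below it, row $l$ of $Y$ lies in an $N_l$-ball of radius $a_l$ (twice this at infinity), so $Y$ ranges over a moderate volume. Hence the Poincaré series $\phi=\sum_{\gamma_1}\Phi_{d_2}(\gamma_1\,\cdot)$ has compact support and moderate $L^2$ norm.

The same lower bound shows that a term of (2.2) which is non-zero at $\gamma_1g_0$ satisfies
$$d_1|\det g_0|/I_i\ge d_0^{-1}2^{-k}X^{-k/n}.$$
Since $I_i\ge q^k$, this gives $d_1\ge q^{k/20}$. So it remains to show that $(\mathcal T\phi)(g_0)$ is negligible, where
$$\mathcal T=\sum_dw_1(\log d)\,\mathcal T_d/d,\qquad w_1\text{ regular and supported in }(k\mathcal L/40,\ \log X).$$

**Lemma 2.3.** — *Apart from a part which contributes negligibly to $(\mathcal T\phi)(g_0)$, the spectrum of $\phi$ consists of isobaric sums of unitary cuspidal representations with total analytic conductor at most $\iota\,\mathcal L^{O(k)}$.*

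*Proof.* — A Poincaré series is orthogonal to the non-generic spectrum. By [23], only such isobaric sums occur.

At a place $v$, let $\mathrm{pr}$ be a projection of the row space onto $(V,N_i)$, of norm at most 1, which kills the fixed rows. Let $\mathrm{sec}$ be an isometric lift of $(V,N_{i+1})$ to the row space, with $\mathrm{sec}(y)\equiv y$ modulo the rows below row $i+1$. For $\kappa\in\mathrm{GL}(V)$ put
$$\tilde\kappa=1+\mathrm{sec}\circ(\kappa-1)\circ\mathrm{pr}.$$
This is a homomorphism. The norm of $\tilde\kappa-1$ is at most the norm of $\kappa-1$ from $N_i$ to $N_{i+1}$.

Right multiplication by $\tilde\kappa$ keeps the fixed rows, sends $g$ to $g\kappa$, and acts affinely on the free rows of $Y$. This holds up to adding rows below row $i+1$ to the first $i$ rows, and $\psi$ is trivial on such operations. So translating $\Phi_{d_2}$ by $\kappa$ amounts to translating $F_C$ by $\tilde\kappa$ and multiplying by $|\det\kappa|^{i-k}$.

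At the large primes $\phi$ is spherical by construction. At the other odd primes it is invariant under the $\kappa$ which preserve the unit ball of $N_i$ and act trivially on its quotient by the unit ball of $N_{i+1}$. At $q$ we use here that $\tilde\kappa$ fixes the last row. The quotient is cyclic of order $\iota_p$, so the conductor divides $\iota_p$ by [18].

At 2 we get invariance under $1+\mathfrak l$, where $\mathfrak l$ is the lattice of maps of norm at most $\frac14$ from $N_i$ to $N_{i+1}$. The Fourier transform of the indicator of $1+\mathfrak l$ is supported where $|\det|\le4^k\iota_2$. The local functional equation [13] bounds the conductor by this number.

At infinity, Iwasawa coordinates are analytic on a fixed operator-norm ball about the identity. So a derivative of order $j$ of $F_\infty$, along matrices of norm at most 1, is at most $(nj)^{O(j)}$. The form $N_{i+1}^2-N_i^2$ has rank at most one. Hence, in a suitable $N_i$-orthonormal basis, the elementary matrices have norm 1 from $N_i$ to $N_{i+1}$, except in one column, where they have norm $\iota_\infty$.

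The Capelli determinant $\mathcal C(s)$ acts by $\prod(s+\nu_l)$, where $(\nu_l)$ is the infinitesimal character. Each of its monomials has one factor from each column. So $\mathcal C(s)^J\phi$ and its derivatives of order $O(k^2)$ have norm at most a moderate multiple of $(\iota_\infty\mathcal L^{O(k)})^J$, for $J=\lfloor\mathcal L^{11}\rfloor$ and $s=0,\dots,k$.

The operator $\mathcal T$ has moderate norm, and the Sobolev constant at $g_0$ is moderate. We may therefore discard the spectrum on which one of these $k+1$ eigenvalues exceeds $\iota_\infty\mathcal L^{Ck}$, for a large $C$. On the rest, interpolation bounds the coefficients of $\prod(s+\nu_l)$. It therefore bounds the Mahler measure $\prod\max(1,|\nu_l|)$ by $\iota_\infty\mathcal L^{O(k)}$. ∎

On the spectrum retained, the constituents and their contragredients stay in $\mathcal X_1$ after shifts by $|\tau|\le W$. Apply Fourier inversion to $w_1$, and Proposition 1.5 to each constituent. Up to a negligible error, the eigenvalue of $\mathcal T$ is the integral of $w_1$ against a convolution of at most $k$ twisted copies of $\mathfrak m$. This convolution vanishes on $(k\mathcal L/50,\log X)$, which contains the support of $w_1$. So the eigenvalue is negligible, and Sobolev's inequality proves Theorem 2.1. ∎

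*Note 2.4.* — For $A=B=h=1$, the factor $X^3$ above can be replaced by $4^n<q$. The non-scalar terms then vanish by their support alone, and the same holds for derivatives of $F_\infty$. Apply this to the $J$-th power of the Casimir operator. It follows that, for an absolute $C$, the $\pi$ with $\max|\mu_j|>\mathcal L^C$ have negligible weight. We discard them from now on.

## 3. The ratios formula

Put $a=\mathcal L^{-3/2+4\varepsilon}$, so that $a\theta\mathcal L=\mathcal L^\varepsilon$. Let $M^\flat=e\big((\varpi\mathbf 1_{\mathcal D}-1)\mathbf 1_{d\le X}\big)$. With a cutoff $v$ equal to 1 up to $\frac12$ and to 0 from 1 on, define
$$\mathcal M(s)=\sum_dv\Big(\frac{20\log d}{n}\Big)\frac{M^\flat_d}{d^s}\ \cdot\ \sum_dv\Big(\frac{\log d}{2\theta\mathcal L}\Big)\frac{M^\sharp_d}{d^s}.$$
Formally $L(s)=e(d^{-s})=\sum\lambda_l\,l^{-s}$, and $\lambda_l$ has one row at each prime. For $l\le q^{3/4}$ and $|s|\le2\mathcal L^{10}$, the product $\lambda_l\mathcal M(s)$ is a moderate combination of elements $A$ as in Theorem 2.1.

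Let $\zeta_2(s)=(1-2^{-s})\zeta(s)$ and
$$Z(\alpha,\beta;\gamma,\delta)=\frac{\zeta_2(1+\alpha+\beta)\,\zeta_2(1+\gamma+\delta)}{\zeta_2(1+\alpha+\delta)\,\zeta_2(1+\beta+\gamma)}.$$
Fix $s=\frac12+it$ with $|t|\le\mathcal L^{10}$. For shifts of real part at least $a$,
$$\big\langle L(s+\alpha)\mathcal M(s+\gamma),\ L(s+\bar\beta)\mathcal M(s+\bar\delta)\big\rangle=Z(\alpha,\beta;\gamma,\delta)+\text{small}.\tag{3.1}$$
To see this, write the two cutoffs as Mellin integrals and move them to real parts $-1/y_0$ and $-a/2$. By (1.1) all exponentials that occur have norm $\mathcal L^{O(1)}$. The gains are $e^{-n/40y_0}$ and $e^{-\mathcal L^\varepsilon/2}$. The residue is given by (1.1), and in its exponent $b$ and the prime powers beyond $X$ make a small change.

Write $L(z,\pi)=\Theta(z)L(1-z,\tilde\pi)$ and $\Omega(x)=-(\Theta'/\Theta)(s+x)$. The function $\Omega$ collects the conductor and archimedean terms of the explicit formula. For $|x|\le\frac14$ it equals $\log(2^{n+1}q)+O(n\log\mathcal L)$. We have Gauss's integral
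$$\frac{\Gamma_{\mathbb R}'}{\Gamma_{\mathbb R}}(u)=\text{const}+\int_0^\infty\frac{e^{-2\tau}-e^{-u\tau}}{1-e^{-2\tau}}\,d\tau .$$
Restricting it to $e^{-\log^2\mathcal L}\le\tau\le\log^2\mathcal L$ makes a small error. So, up to a small error, the logarithmic derivative of the gamma factor is a moderate combination of multipliers. By Taylor expansion to order $\log\mathcal L$, so is the archimedean part of $\exp(-\int\Omega)$ over a path of length $O(\mathcal L^{-1+\varepsilon/2})$.

The next formula has the shape conjectured for ratios by Conrey, Farmer and Zirnbauer [7].

**Proposition 3.1.** — *If $\alpha,\beta,\gamma,\delta$ have real part at least $a$ and modulus at most $1/\mathcal L$, then*
$$\mathbb E\Big[L(s+\alpha)\mathcal M(s+\gamma)\overline{L(s+\bar\beta)\mathcal M(s+\bar\delta)}\Big]=Z(\alpha,\beta;\gamma,\delta)+\mathbb E\Big[e^{-\int_{-\beta}^\alpha\Omega}\Big]Z(-\beta,-\alpha;\gamma,\delta)+\text{small}.$$
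*A product of one or two factors $L(s+\alpha)\mathcal M(s+\gamma)$ and a multiplier $h$ has mean $\mathbb E[h]+O(e^{-c\mathcal L^2})$.*

*Proof.* — Let $\hat g(z)=\int g(y)e^{zy}dy$, where $g$ is now a bump of mass 1 on $[1.4\mathcal L,1.5\mathcal L]$. Put $H(z)=\exp(-\int_{-\beta+z}^{\alpha-z}\Omega)$. The functional equation gives $L(s+\alpha,\pi)L(\bar s+\beta,\tilde\pi)=I_++I_-$, where
$$I_+=\int L(s+\alpha+z,\pi)L(\bar s+\beta+z,\tilde\pi)\,\frac{\hat g(z)\,dz}{2\pi iz},$$
$$I_-=\int H(z)\,L(s-\beta+z,\pi)L(\bar s-\alpha+z,\tilde\pi)\,\frac{\hat g(-z)\,dz}{2\pi iz}.$$
Both integrals are on a vertical line to the right of 0.

The first is a sum of $\lambda_l\overline{\lambda_{l'}}$ over $ll'\le q^{3/2}$. In each term $l$ or $l'$ is at most $q^{3/4}$. So Theorem 2.1 or its conjugate applies to every term.

In the second, a move to $\mathrm{Re}\,z=\mathcal L$ bounds the coefficient of $\lambda_l\overline{\lambda_{l'}}$ by $(q^{2/3}/ll')^{\mathcal L}$. Here we use Stirling's formula, the Gevrey decay of $\hat g$, and $n\log\mathcal L=o(\mathcal L)$. Since $|\mathcal M|\le X^{O(1)}$, we may cut both series off between $q^{0.7}$ and $q^{3/4}$, and then return to $\mathrm{Re}\,z=2/\mathcal L$.

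There the product of the two series and the two mollifiers has mean modulus $\mathcal L^{O(1)}$, by Cauchy's inequality, Theorem 2.1 and (3.1). We may thus restrict to $|z|\le\mathcal L^{-1+\varepsilon/2}$, approximate $H$ by multipliers, and apply Theorem 2.1. Then we remove the cutoffs again. By (3.1), the mean in question is, up to a small error,
$$\int_{(2/\mathcal L)}\Big(Z(\alpha+z,\beta+z;\gamma,\delta)\,\hat g(z)+\mathbb E[H(z)]\,Z(z-\beta,z-\alpha;\gamma,\delta)\,\hat g(-z)\Big)\frac{dz}{2\pi iz}.$$

Move the part $|\mathrm{Im}\,z|\le\mathcal L^{-1+\varepsilon/2}$ to $\mathrm{Re}\,z=-\mathcal L^{-1+\varepsilon/2}$. The integral over the new contour is small. The first term has a pole at $z=-(\alpha+\beta)/2$. The second has one at $z=(\alpha+\beta)/2$, where $H=1$. These residues cancel, and the residue at 0 is the stated main term.

For the last assertion, cut off each $L$-series at $q^{3/2}$ by means of $\hat g$, and use Theorem 2.1 with $A=1$. ∎

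## 4. The zeros

Take all shifts equal to $a$ in Proposition 3.1. The second main term vanishes, so $\mathbb E|L\mathcal M-1|^2$ is small on the line $\mathrm{Re}\,z=\frac12+a$, up to height $\mathcal L^{10}$.

To the right of that line, $|L\mathcal M(z)|\le X^{O(1)}(2+|z|)^n$. Apply Cauchy's formula at a point $z_0$, with the damping factor $(1+(z-z_0)/N)^{-N}$ and $N=\lfloor\mathcal L^3\rfloor$. By Chebyshev's inequality there is a set $\mathcal G$ of representations, with complement of small weight, on which
$$L\mathcal M(z_0)=1+\text{small}\qquad\text{for all }z_0\text{ with }\tfrac12+2a\le\mathrm{Re}\,z_0\le1,\ |\mathrm{Im}\,z_0|\le\mathcal L^5.\tag{4.1}$$
For $\pi\in\mathcal G$, every zero of height at most $\mathcal L^5$ is therefore within $2a$ of the critical line.

We now count close pairs. The passage from ratios to pair correlation follows Conrey and Snaith [9]. The use of close pairs to detect off-line zeros appears in [14].

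Let $|t|\le\mathcal L$ and $a'=100a$. For a zero $\rho$ put $x_\rho=\rho-s$, and define
$$\kappa(x)=\frac{a'^4}{(a'^2-x^2)(4a'^2-x^2)},\qquad S=\sum_{\rho\ne\rho'}\kappa(x_\rho)\kappa(x_{\rho'}),$$
with zeros listed according to multiplicity. The sum $S$ is real. On $\mathcal G$ every $\kappa(x_\rho)$ has argument less than $\frac1{10}$ in absolute value, so every term has positive real part. A multiple or off-line zero with $|\mathrm{Im}\,\rho-t|\le a'$ then forces $S\gg1$.

**Lemma 4.1.** — $\mathbb E[\mathbf 1_{\mathcal G}S]\ll(a\mathcal L)^4$.

*Proof.* — Let $u(\alpha)$ be the logarithmic derivative of the completed $L$-function at $s+\alpha$. Put $c_{\pm a'}=\mp\frac16$ and $c_{\pm2a'}=\pm\frac1{12}$. Hadamard's product gives $a'\sum c_\alpha u(\alpha)=-\sum_\rho\kappa(x_\rho)$ and
$$S=a'^2\sum_{\alpha,\alpha'}c_\alpha c_{\alpha'}\big(u(\alpha)u(\alpha')+u[\alpha,\alpha']\big),$$
where $u[\alpha,\alpha']$ is the divided difference.

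For $\alpha>0$ we have $u=\ell_+(\alpha)+(L'/L)(s+\alpha)$. For $\alpha<0$ we have $u=-\ell_-(\alpha)-\overline{(L'/L)(s-\alpha)}$. The functions $\ell_\pm$ come from the conductor and the gamma factors. They are holomorphic and $O(\mathcal L)$ near 0, and $\ell_++\ell_-=\Omega$.

Put $\mathcal U(\alpha)=(L'\mathcal M)(s+\alpha)$. By Proposition 3.1 it has mean square $\mathcal L^{O(1)}$. So (4.1) allows us to replace $L'/L$ by $\mathcal U$ on $\mathcal G$, with a small error in the mean.

After this replacement, the quadratic part of $S$ is the square of a real number. Dropping $\mathbf 1_{\mathcal G}$ can only increase its mean. In the linear part, dropping $\mathbf 1_{\mathcal G}$ makes a small error.

Write $2x\zeta_2(1+x)=e^{f(x)}$, so that $f(0)=0$. Differentiate Proposition 3.1 by Cauchy's formula. The means of $\mathcal U$, $\mathcal U'$, $\ell_\pm\mathcal U$ and $\mathcal U(\alpha)\mathcal U(\alpha')$ are small. For $\alpha>0>\alpha'$ and $x=\alpha-\alpha'$,
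$$\mathbb E\big[\mathcal U(\alpha)\overline{\mathcal U(-\alpha')}\big]=f''(x)+x^{-2}\,\mathbb E\Big[1-e^{f(x)+f(-x)-\int_{\alpha'}^\alpha\Omega}\Big]+\text{small}.$$
Hence $\mathbb E[\mathbf 1_{\mathcal G}S]\le a'^2\,\mathbb E\sum c_\alpha c_{\alpha'}V(\alpha,\alpha')+\text{small}$. According to the signs of $\alpha$ and $\alpha'$, the function $V$ is
$$V_{\pm\pm}=\ell_\pm(\alpha)\ell_\pm(\alpha')\pm\ell_\pm[\alpha,\alpha'],$$
$$V_{+-}=-\ell_+(\alpha)\ell_-(\alpha')-f''(x)+\frac{e^{f(x)+f(-x)-\int_{\alpha'}^\alpha\Omega}-1+x\big(\ell_+(\alpha)+\ell_-(\alpha')\big)}{x^2},$$
or $V_{-+}(\alpha,\alpha')=V_{+-}(\alpha',\alpha)$.

The last numerator vanishes to second order at $x=0$. So all four functions are holomorphic and $O(\mathcal L^2)$ for $|\alpha|,|\alpha'|\le1/\mathcal L$. Expand them at the origin.

The linear terms drop out, because $\sum c_\alpha\alpha=0$ over each sign. The constant terms contribute $\frac1{144}(V_{++}+V_{--}-2V_{+-})(0,0)$. This is zero, because
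$$V_{+-}(0,0)=-\ell_+\ell_-+\tfrac12\Omega^2-\tfrac12\Omega'+\ell_+'=\tfrac12(\ell_+^2+\ell_+')+\tfrac12(\ell_-^2-\ell_-').$$
The remainder is $O(a^2\mathcal L^4)$, and the lemma follows. ∎

For $T\le\mathcal L$, cover $[-T,T]$ by $O(T/a)$ intervals of length $2a'$. The representations with a multiple or off-line zero in one of them have weight $O(Ta^3\mathcal L^4)=O(T\mathcal L^{-1/2+12\varepsilon})$. For larger $T$ this bound is trivial. We have proved:

**Theorem 4.2.** — *Let $K$ be good and large, and let the prime $q\in[q_0,2q_0]$ satisfy (1.5). For $T\ge1$, outside a set of $\pi$ of weight $O(T(\log q)^{-1/2+12\varepsilon})$, every non-trivial zero of $L(s,\pi)$ with $|\mathrm{Im}\,s|\le T$ is simple and lies on the critical line.*

Good $K$ are unbounded, and (1.5) fails for at most $\sqrt{q_0}$ primes. This gives the Theorem and the Corollary stated at the beginning.

*Note 4.3.* — For $T=(\log q)^{1/2-13\varepsilon}$ the conclusion concerns about $(T/\pi)\log q$ zeros of each $L$-function. Their contribution to Weil's form is non-negative for every test function, whatever its support.

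*Note 4.4.* — The rank must grow with $q$, since the index $X^{7/n}$ of §2 has to be small. The theorem says nothing about an $L$-function given in advance, such as $\zeta$. The choice of $q_0$ serves only to avoid possible Siegel zeros of the cusp forms in $\mathcal X_6$.
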